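\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=0.85in]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\re}{\mathrm{e}}
\newcommand{\de}{\mathrm{d}}
\renewcommand{\u}{\mathbf{u}}
\renewcommand{\v}{\mathbf{v}}
\newcommand{\Ups}{\mathbf{u}_{\mathrm{ps}}}
\newcommand{\uwt}{\mathbf{u}_{\mathrm{wt}}}
\newcommand{\cps}{c_{\mathrm{ps}}}
\newcommand{\etaps}{\eta_{\mathrm{ps}}}
\newcommand{\Cub}{C_{\mathrm{ub}}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\head}[1]{\medskip\noindent\textbf{#1}}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{corollary}[prop]{Corollary}
\newtheorem*{thminf}{Main result (informal summary)}
\numberwithin{equation}{section}

\begin{document}

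\begin{center}
{\Large\bfseries Global selection of pushed pattern-forming fronts\\[2pt] in the FitzHugh--Nagumo system}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We prove a global form of the marginal stability conjecture for pushed pattern-forming fronts in the oscillatory FitzHugh--Nagumo system. Once the recovery rate is small enough, every nontrivial, compactly supported disturbance of the activator with values in $[0,1]$ develops into two pushed fronts. Convergence is exponential, and the wave train selected by the fronts fills regions that grow linearly in time. More generally, it suffices that the disturbance decays faster than an explicit exponential rate, which is sharp. Avery, Carter, and de Rijk recently proved selection for data that are close to the front on the whole line, a class that contains no compactly supported function. We remove the closeness assumption in two steps. A Liouville theorem shows that perturbations in the wake cannot keep up with the front, whatever their amplitude. A pointwise estimate then shows that the leading edge stays positive for all time, although the system has no comparison principle. The proof uses no spectral hypotheses.
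\end{abstract}

\section{Introduction}

A localized disturbance of an unstable state grows and spreads. In oscillatory media the invaded region fills with a periodic pattern. Simulations indicate that the speed of the invasion and the wave number of the pattern do not depend on the details of the disturbance~\cite{DL,vS,CS}. The \emph{marginal stability conjecture} predicts both quantities by singling out one front from a family of traveling waves. This front is called \emph{pulled} if its speed is set by the linearization at the unstable state, and \emph{pushed} if it travels faster.

For scalar equations, convergence to pushed fronts from large classes of steep data is classical~\cite{Stokes,Rothe}. There are also global results for gradient systems~\cite{OBR}. Without an order or gradient structure, selection has been proved for data near a front: see~\cite{AS} for pulled fronts with a constant wake, and~\cite{ACR} for pushed fronts with a periodic wake. The conjecture itself concerns localized disturbances, which are far from any front. This paper treats such disturbances in the FitzHugh--Nagumo system
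\begin{equation}\label{e:FHN}
u_t=u_{xx}+f(u)-w,\qquad w_t=\eps(u-\gamma w),\qquad f(u)=u(u+a)(1-a-u),
\end{equation}
for $\u=(u,w)$ and $x\in\R$. Throughout, $0<a<\frac13$ and $0<\gamma<4$ are fixed and $\eps>0$ is small. The only constant equilibrium is then $\u=0$, and it is unstable.

\head{Existence of pushed fronts.} We set $\alpha=f'(0)=a(1-a)$, $\ell=\sqrt{1-a+a^2}$, and
\[
c_0=\frac{1+a}{\sqrt2},\qquad c_*=\frac{\ell}{\sqrt2},\qquad \eta_-=\sqrt2\,a,\qquad \eta_+=\frac{1-a}{\sqrt2}.
\]
The rates $\eta_\pm$ are the roots of $k^2-c_0k+\alpha$, and
\begin{equation}\label{e:order}
0<\eta_-<\tfrac12c_0<\eta_+<c_*<c_0 .
\end{equation}

\begin{thm}[{Carter and Scheel~\cite[Theorem 1.3]{CS}; see also~\cite[Theorem 1.1]{ACR}}]\label{t:exist}
For all small $\eps>0$ there are numbers $\cps=c_0+\mathrm O(\eps)$ and $\etaps=\eta_++\mathrm O(\eps)$, and solutions $\Ups(x-\cps t)$ and $\uwt(x-\cps t)$ of~\eqref{e:FHN} with smooth nonconstant profiles, such that $\uwt$ is periodic and
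\[
|\Ups(\xi)|\le C\re^{-\etaps\xi}\quad(\xi\ge0),\qquad |\Ups(\xi)-\uwt(\xi)|\le C\re^{\eta_*\xi}\quad(\xi\le0).
\]
The constants $C,\eta_*>0$ may depend on $\eps$.
\end{thm}

\head{Global selection of pushed fronts.} Precise statements are given in Section~\ref{s:main}.

\begin{thminf}
Let $\eps$ be small. Every solution of~\eqref{e:FHN} with $w(\cdot,0)=0$ and with $u(\cdot,0)$ nontrivial, compactly supported, and between $0$ and $1$ converges exponentially to a translate of the pushed front in the region $x\ge c't$. Here $c'$ may be taken close to $c_*$, and the threshold for $\eps$ does not depend on the initial condition. The same holds for all data that obey a fixed bound and are close to the front near and ahead of its interface, regardless of their shape in the wake.
\end{thminf}

\subsection{Overview, challenges, and related work}

\noindent\textbf{Local selection.} The closest earlier result is that of Avery, Carter, and de Rijk~\cite[Theorem 2.4]{ACR}. Its spectral hypotheses were verified by the same authors and Scheel~\cite{ACRSwt,ACRSsp}. It concerns data $\Ups+\v_0$ for which $\omega_0\v_0$ is small in $H^3\times H^2$. The weight $\omega_0$ equals $1$ on the left and $\re^{\eta_0\xi}$ on the right, where $\eta_0$ lies between $\sqrt\alpha+\mathrm O(\eps)$ and $\etaps$. Such data may vanish on a right half-line, but they already contain the selected wave train on a left half-line. The stability result for pulled fronts in~\cite{ACRSpl} is also local. To our knowledge, no pattern-forming front has previously been shown to attract compactly supported data.

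\head{Large perturbations in the wake.} A compactly supported function differs from $\Ups$ by an amount of order one on a half-line. A weight $\re^{\eta\xi}$ makes this difference small and stabilizes the linearization~\cite{Sattinger}, but the nonlinear terms are not small in the weighted norm. The usual remedy is to keep the perturbation small in a second, unweighted norm~\cite{PW,ES,ACR}. This is impossible for our data, so we need to bound the speed at which large perturbations invade the wave train. We show that $c_*$ is such a bound as $\eps\to0$. The same speed separates trigger waves from phase waves in~\cite{CS}. Since $c_*<c_0$, the front leaves all such perturbations behind.

\head{Reaching the front.} On bounded time intervals, \eqref{e:FHN} is close to the Nagumo equation
\begin{equation}\label{e:Nag}
u_t=u_{xx}+f(u).
\end{equation}
For fixed $\eps$, however, a small disturbance may need a time much longer than $1/\eps$ to form a front. Meanwhile $u$ oscillates and changes sign in the invaded region. We have to show that these sign changes never reach the leading edge, where the instability would amplify them.

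\head{Earlier methods.} Exponentially weighted energies go back to Fife and McLeod~\cite{FM} and were developed further in~\cite{GR,MN,OBR}. Writing such an energy as the square of a ``shape defect'' is an idea of An, Henderson, and Ryzhik~\cite{AHR}, of which Lemma~\ref{l:energy} is a variant. Deducing estimates from Liouville theorems by compactness is a standard device, see for instance~\cite{PQS}, and it is used for scalar fronts in~\cite{BH}. Step~1 in the proof of Proposition~\ref{p:pos} adapts Glaeser's inequality for nonnegative functions.

\subsection{Notation}

We use the maximum norm on $\R^2$, write $\Cub$ for the bounded, uniformly continuous functions on $\R$, and set
\[
\|\v\|_\kappa=\sup_{\xi\in\R}\re^{\kappa\xi}|\v(\xi)|,\qquad H=L^2(\R,\re^{c_0\xi}\de\xi).
\]
We write $\Ups=(U,W)$ and fix a rate $\kappa_+\in(\frac12c_0,\eta_+)$. With $y(u)=u-\frac13(1-2a)$ we have
\begin{equation}\label{e:cubic}
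f'(u)=\tfrac13\ell^2-3y(u)^2,\qquad f(u+v)-f(u)=\big(f'(u)-3y(u)v-v^2\big)v .
\end{equation}
From Section~\ref{s:front} on, constants $C$ are independent of $\eps$ and of the initial condition unless we say otherwise.

\subsection{Outline of paper}

Section~\ref{s:main} states the results and Section~\ref{s:tech} describes the proofs. Section~\ref{s:front} identifies the limits of the front as $\eps\to0$, and Section~\ref{s:liou} proves Liouville theorems for them. Stability with an arbitrary wake follows in Section~\ref{s:stab}. Section~\ref{s:edge} treats the leading edge, and Section~\ref{s:glob} proves global selection. We close with a discussion in Section~\ref{s:disc}.

\section{Main result}\label{s:main}

We translate $\Ups$, and $\uwt$ with it, so that $\xi=0$ is the largest solution of $U(\xi)=\frac12(1-a)$; see Lemma~\ref{l:interface}.

\subsection{Statement of main result}

\begin{thm}[Global selection]\label{t:global}
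Fix $M>0$, $\eta_1>\sqrt2\,a$, and $c'\in(c_*,c_0)$. There exist $\eps_0,\mu>0$ such that the following holds for every $\eps\in(0,\eps_0)$. Let $\u$ solve~\eqref{e:FHN} with $\u(\cdot,0)=(u_0,0)$, where
\begin{equation}\label{e:data}
u_0\in\Cub,\qquad 0\le u_0\le M,\qquad u_0\not\equiv0,\qquad \|u_0\|_{\eta_1}<\infty .
\end{equation}
\begin{itemize}
\item[(i)] \emph{(Convergence to the front).} There are $x_\infty\in\R$ and $C>0$, depending on the solution, such that
\begin{equation}\label{e:cone}
\sup_{x\ge c't}\big|\u(x,t)-\Ups(x-\cps t-x_\infty)\big|\le C\re^{-\mu t},\qquad t\ge0 .
\end{equation}
\item[(ii)] \emph{(Selection of the wave train).} For every $c''\in(c',\cps)$, the quantity
\[
\sup_{c't\le x\le c''t}\big|\u(x,t)-\uwt(x-\cps t-x_\infty)\big|
\]
tends to zero exponentially as $t\to\infty$.
\item[(iii)] \emph{(Robustness).} There is $\delta>0$, depending on the solution, such that (i) and (ii) also hold, with other $x_\infty$ and $C$, for all data $\tilde\u_0\in\Cub$ with $\|\tilde\u_0\|_{L^\infty}\le M$ and $\|\tilde\u_0-(u_0,0)\|_{\eta_1}\le\delta$.
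\end{itemize}
\end{thm}

The threshold $\eps_0$ involves no lower bound on $u_0$, no bound on $\|u_0\|_{\eta_1}$, and no information on the support. The rate $\sqrt2\,a$ cannot be lowered; see Section~\ref{s:disc}. Applying the theorem also to $\u(-x,t)$ gives the following.

\begin{corollary}[Selection from compactly supported data]
Fix $c'\in(c_*,c_0)$. There exist $\eps_0,\mu>0$, depending only on $a$, $\gamma$, and $c'$, with the following property. If $\eps<\eps_0$ and $u_0\colon\R\to[0,1]$ is continuous, compactly supported, and not identically zero, then there are $x_\pm\in\R$ and $C>0$ such that the solution with data $(u_0,0)$ satisfies
\[
\sup_{\pm x\ge c't}\big|\u(x,t)-\Ups(\pm x-\cps t-x_\pm)\big|\le C\re^{-\mu t},\qquad t\ge0 .
\]
\end{corollary}

\subsection{Stability with an arbitrary wake}

The proof rests on a stability theorem that has no sign condition.

\begin{thm}[Nonlinear stability with an arbitrary wake]\label{t:stab}
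Fix $M>0$, $\eta\in(\eta_-,\frac12c_0)$, and $c'\in(c_*,c_0)$. There exist $\eps_0,\delta_0,\mu,C>0$ such that the following holds for every $\eps\in(0,\eps_0)$. If $\u_0\in\Cub$ satisfies
\[
\|\u_0\|_{L^\infty}\le M,\qquad E_0:=\|\u_0-\Ups\|_\eta\le\delta_0,
\]
then there is $x_\infty$ with $|x_\infty|\le CE_0$ such that the solution with data $\u_0$ satisfies~\eqref{e:cone} and
\begin{equation}\label{e:wdecay}
\|\u(\cdot+\cps t+x_\infty,t)-\Ups\|_\eta\le CE_0\re^{-\mu t},\qquad t\ge0 .
\end{equation}
\end{thm}

The condition on $E_0$ places no restriction on $\u_0$ on a half-line $(-\infty,-R]$, with $R$ independent of $\eps$. Since $\eta_-<\sqrt\alpha$, we may take $\eta<\eta_0$, so sufficiently small perturbations in the sense of~\cite{ACR} are covered. Theorems~\ref{t:global} and~\ref{t:stab} therefore extend the selection statements in~\cite[Theorem~2.4(iii) and Corollary~2.5]{ACR}. For its smaller class of data, that paper also describes the whole wake. We make no claim about the region $x<c't$.

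\section{Overview of techniques}\label{s:tech}

\noindent\textbf{Compactness.} In a norm with weight $\re^{\eta\xi}$, transport damps the perturbation of $w$ at a rate of order one, while $u$ forces it only at order $\eps$. If Theorem~\ref{t:stab} failed, we could therefore extract a nontrivial ancient solution of a \emph{scalar} equation as $\eps\to0$. At the interface and ahead of it, this equation is linear. In the wake it is nonlinear, and it is posed around a plateau or a fast jump of the wave train.

\head{Liouville theorems.} On a plateau, the weighted energy is a sum of squares for every speed above $c_*$. This excludes ancient solutions of any amplitude. Near a jump, an explicit barrier first pushes the perturbation back to the jump, and the energy then forces it to be stationary.

\head{A local clock.} We measure the age of a point by $I(x,t)=\int_0^t|u(x,s)|\,\de s$, which satisfies $|w|\le\eps I$ when $w(\cdot,0)=0$. We prove that $u\ge\theta\min\{1,I\}$ until $I$ is large. Hence $w/u=\mathrm O(\eps)$ at young points, however small $u$ is there. Integrating the equation in time shows that young points have young neighbors, which allows us to use Harnack's inequality. At older points, a stationary barrier keeps the sign changes of the wake away.

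\head{Results used without proof.} Besides Theorem~\ref{t:exist}, we use standard parabolic theory (comparison, interior estimates, and Harnack's inequality~\cite{Lieberman}), standard ODE theory, and the following spreading theorem. It is due to Aronson and Weinberger~\cite{AW}; the value of the speed is due to Hadeler and Rothe~\cite{HR}.

\begin{thm}\label{t:AW}
If $u$ solves~\eqref{e:Nag} with $0\le u(\cdot,0)\le1-a$ and $u(\cdot,0)\not\equiv0$, then $\min_{|x|\le ct}u(x,t)\to1-a$ as $t\to\infty$, for every $0<c<c_0$.
\end{thm}

\section{The front in the singular limit}\label{s:front}

\noindent\textbf{A priori bounds.} Let $\eps\le1$. Fix $K\ge\max\{M+1,\gamma M\}$ so large that $\operatorname{sgn}(u)f(u)<-|u|/\gamma$ for $|u|\ge K$. The rectangle $\Q=\{|u|\le K,\ |w|\le K/\gamma\}$ is positively invariant~\cite{RS}, so data in $\Cub$ with values in $\Q$ give global solutions. \emph{All solutions of~\eqref{e:FHN} below take values in $\Q$.} Since $w$ is Lipschitz in time, $u$ is classical for $t>0$, and
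\begin{equation}\label{e:reg}
|u_x|+|u_t|\le C,\qquad t\ge1 .
\end{equation}
Let $0<\kappa\le1$. By Duhamel's formula and Gr\"onwall's inequality, any two solutions satisfy
\begin{equation}\label{e:gron}
\|\u(t)-\tilde\u(t)\|_\kappa\le\re^{C(t-s)}\|\u(s)-\tilde\u(s)\|_\kappa,\qquad t\ge s .
\end{equation}
This holds both in the variable $x$ and in the variable $\xi=x-\cps t$.

\head{The interface.} The profile of the front solves
\begin{equation}\label{e:tw}
U''+\cps U'+f(U)=W,\qquad \cps W'=-\eps(U-\gamma W).
\end{equation}
Let $p_0(u)=u(1-a-u)/\sqrt2$. Every solution of $U'=-p_0(U)$ solves $U''+c_0U'+f(U)=0$. One of them is the pushed Nagumo front $U_0(\xi)=(1-a)/(1+\re^{\eta_+\xi})$.

\begin{lemma}\label{l:interface}
For small $\eps$, the front takes values in $\Q$ and can be normalized as in Section~\ref{s:main}. It satisfies
\[
|\Ups(\xi)|+|\Ups'(\xi)|\le C\min\{1,\re^{-\kappa_+\xi}\},\qquad |W'|\le C\eps ,
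\]
and $\Ups\to(U_0,0)$ in $C^1_{\mathrm{loc}}$ as $\eps\to0$.
\end{lemma}

\begin{proof}
Let $S=\|U\|_{L^\infty}$. Since $W$ is bounded, the second equation in~\eqref{e:tw} gives $|W|\le S/\gamma$. Evaluating the first equation at approximate extrema of $U$ gives $\pm f(\pm S)\ge-S/\gamma$ for one of the signs. Thus $S<K$, and~\eqref{e:tw} yields $|U'|\le C$ and $|W'|\le C\eps$.

View~\eqref{e:tw} as a system for $(U,U',W)$. For $\eps=0$ and speed $c_0$, its eigenvalues at the origin are $0$, $-\eta_-$, and $-\eta_+$. For nearby parameters, the orbits that decay faster than $\re^{-\kappa_+\xi}$ thus form a one-dimensional strong stable manifold. It depends continuously on the parameters, with uniform decay estimates near the origin. By Theorem~\ref{t:exist}, the front is one of its two branches. For $\eps=0$ the manifold lies in $\{W=0,\ U'=-p_0(U)\}$. The branch with $U<0$ leaves $\Q$ in finite backward time, and so does its continuation for small $\eps$. The front is therefore the continuation of the other branch, which is $U_0$.
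\end{proof}

\head{The wake.} A \emph{layer} is a bounded solution $U_*\colon\R\to\R$ of
\[
U_*''+c_0U_*'+f(U_*)=w_*
\]
for some constant $w_*$. The function $\frac12(U_*')^2+\int_0^{U_*}(f-w_*)$ has derivative $-c_0(U_*')^2$. Hence $U_*$ converges at $\pm\infty$ to roots of $f=w_*$, and these are distinct unless $U_*$ is constant. We call $U_*$ a \emph{wake layer} if $f'(U_*(+\infty))\le0$. Along a sequence $\eps_n\to0$, we write $(U_n,W_n)$ for the fronts.

\begin{lemma}\label{l:wake}
If $\eps_n\to0$ and $\xi_n\to-\infty$, then a subsequence of $U_n(\xi_n+\cdot)$ converges locally uniformly to a wake layer.
\end{lemma}

\begin{proof}
By Lemma~\ref{l:interface} and~\eqref{e:tw}, a subsequence of $(U_n,W_n)(\xi_n+\cdot)$ converges in $C^1_{\mathrm{loc}}$ to $(U_*,w_*)$, where $U_*$ is a layer. Suppose that $f'(U_*(+\infty))>0$. Let $\phi$ be the inverse of $f$ on the interval $\{f'>0\}$. Choose a compact interval $J$ in the domain of $\phi$ with $0$ and $w_*$ in its interior. While $W\in J$, the vector $z=(U-\phi(W),U')$ satisfies
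\[
z'=B(W)z+\mathrm O(|z|^2+\eps),\qquad B(W)=\begin{pmatrix}0&1\\-f'(\phi(W))&-c_0\end{pmatrix}.
\]
The matrix $B(W)$ is stable. Let $P(W)>0$ solve $B^\top P+PB=-\mathrm{Id}$, and set $Y=z^\top P(W)z$. Then $Y'=-|z|^2+\mathrm O(|z|^3+\eps|z|)$. Moreover,
\[
\phi(W)-\gamma W=\phi\,\big(1-\gamma(\phi+a)(1-a-\phi)\big)
\]
has the sign of $W$, because $(\phi+a)(1-a-\phi)\le\frac14$ and $\gamma<4$. So $W'$ points into $J$ at both endpoints when $z$ is small. Consequently, for small $r>0$ and then small $\eps$, the set $\{W\in J,\ Y\le r^2\}$ is forward invariant, and $f'(U)>0$ on it.

For a large fixed $\xi_*$ and all large $n$, the $n$-th front lies in this set at $\xi_n+\xi_*$. Hence $f'(U_n)>0$ on $[\xi_n+\xi_*,\infty)$. This contradicts $U_n\to U_0$, since $f'(U_0(-\infty))=-(1-a)<0$.
\end{proof}

\section{Liouville theorems}\label{s:liou}

Given a layer $U_*$ and a number $A\ge0$, we study solutions of
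\begin{equation}\label{e:anc}
V_t=V_{\xi\xi}+c_0V_\xi+\big(f'(U_*)-3y(U_*)AV-A^2V^2\big)V,\qquad \xi\in\R,\quad t\le0,
\end{equation}
for which $AV$ is bounded. If $A>0$, then $v=AV$ solves
\begin{equation}\label{e:v}
v_t=v_{\xi\xi}+c_0v_\xi+f(U_*+v)-f(U_*).
\end{equation}
If $A=0$, the equation is the linearization at $U_*$. Interior estimates transfer exponential bounds on $V$ to $V_\xi$, $V_{\xi\xi}$, and $V_t$, and we use this without further comment.

\begin{thm}[Liouville theorem in the wake]\label{t:liou}
There exists $\lambda_*>0$ with the following property. Let $U_*$ be a wake layer, and let
\begin{equation}\label{e:ks}
0<\kappa<\tfrac12c_0,\qquad 0\le\sigma<c_0-c_*,\qquad \kappa\sigma<\lambda_* .
\end{equation}
If $V$ solves~\eqref{e:anc}, $AV$ is bounded, and $|V|\le C\re^{-\kappa(\xi+\sigma t)}$, then $V\equiv0$.
\end{thm}

\subsection{Tails and energies}

\begin{lemma}[Steeper tails]\label{l:tail}
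Let $V_t=V_{\xi\xi}+cV_\xi+qV$ on $[R,\infty)\times(-\infty,0]$, with $q$ bounded and $q\le q_0$. Suppose that $|V|\le C\re^{-\kappa\xi-\nu t}$ with $\kappa>0$, and that $k^2-ck+q_0+\nu<0$ for both $k=\kappa$ and $k=\kappa'$. Then $|V|\le C\re^{(\kappa'-\kappa)R}\re^{-\kappa'\xi-\nu t}$.
\end{lemma}

\begin{proof}
Set $\nu_1=-(\kappa^2-c\kappa+q_0+\nu)>0$. For $t\ge t_0$, the function
\[
C\re^{-\nu t}\big(\re^{-\kappa R-\kappa'(\xi-R)}+\re^{-\kappa\xi-\nu_1(t-t_0)}\big)
\]
is a supersolution. It dominates $|V|$ at $t=t_0$ and at $\xi=R$, hence everywhere. Let $t_0\to-\infty$.
\end{proof}

For $c>0$ we define the energy
\[
\E_c[U_*,v]=\int_\R\re^{c\xi}\Big(\tfrac12v_\xi^2+G(U_*,v)\Big)\de\xi,\qquad G(u,v)=-\tfrac12f'(u)v^2+y(u)v^3+\tfrac14v^4 .
\]
We use it only when $v$ and its derivatives are $\mathrm O(\min\{1,\re^{-k\xi}\})$ for some $k>\frac12c$. By~\eqref{e:cubic}, $-G_v=f(u+v)-f(u)$. Along solutions of~\eqref{e:v}, with $c$ in place of $c_0$, we therefore have
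\begin{equation}\label{e:diss}
\frac{\de}{\de t}\E_c=-\int_\R\re^{c\xi}v_t^2\,\de\xi .
\end{equation}

\begin{lemma}[Energy identities]\label{l:energy}
Let $U_*$ be constant and $y=y(U_*)$. Set $b=\frac{\sqrt2}{3}c+2|y|$. Let $p(v)=v(b-v)/\sqrt2$ if $y\le0$, and $p(v)=v(b+v)/\sqrt2$ if $y>0$. Then
\begin{align}
\E_c[U_*,v]&=\frac12\int_\R\re^{c\xi}\Big((v_\xi+p(v))^2+\Gamma v^2\Big)\de\xi,\qquad \Gamma=\frac29c^2+\frac{\sqrt2}{3}c|y|+y^2-\frac13\ell^2,\label{e:square}\\
c\,\E_c[U_*,v]&=\int_\R\re^{c\xi}v_\xi\big(v_{\xi\xi}+cv_\xi+f(U_*+v)-f(U_*)\big)\de\xi .\label{e:poho}
\end{align}
If $f'(U_*)\le0$ and $c>c_*$, then $\Gamma>0$. If $U_*=0$ and $c=c_0$, then $\Gamma=0$ and $p=p_0$.
\end{lemma}

\begin{proof}
By the symmetry $(y,v)\mapsto(-y,-v)$ we may assume $y\le0$. Let $P(v)=\int_0^vp$. Integration by parts gives $-\int\re^{c\xi}v_\xi p(v)=c\int\re^{c\xi}P(v)$, so
\[
\E_c=\int_\R\re^{c\xi}\Big(\tfrac12(v_\xi+p)^2+cP-\tfrac12p^2+G\Big)\de\xi .
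\]
The quartic terms cancel, leaving
\[
cP-\tfrac12p^2+G=\tfrac14\big(\sqrt2\,cb-b^2-2f'(U_*)\big)v^2+\big(\tfrac12b+y-\tfrac{\sqrt2}{6}c\big)v^3 .
\]
By the choice of $b$ and by~\eqref{e:cubic}, this equals $\frac12\Gamma v^2$. Identity~\eqref{e:poho} follows by integrating by parts the terms $(\frac12v_\xi^2)_\xi$ and $G(U_*,v)_\xi$.

The condition $f'(U_*)\le0$ means $|y|\ge\frac13\ell$. The number $\Gamma$ increases with $c$ and $|y|$, and it vanishes at $(c,|y|)=(c_*,\frac13\ell)$. The last assertion follows by inserting $y=-\frac13(1-2a)$ and $c=c_0$.
\end{proof}

\subsection{Proof of Theorem~\ref{t:liou}}

Write $U_\pm=U_*(\pm\infty)$. Choose $\beta>0$ such that $c_1:=c_*+2\beta<c_0-\sigma$.

\head{Step 1: the tail for $A>0$.} In the variable $\zeta=\xi+\sigma t$, the function $v=AV$ solves a linear equation with drift $c_0-\sigma$ and potential $q=f'(U_*)-3y(U_*)v-v^2$. Since $\xi\ge\zeta$ for $t\le0$, we have $q\to f'(U_+)\le0$ as $\zeta\to\infty$, uniformly in $t$. Both $\kappa$ and $c_*+\beta$ lie in $(0,c_0-\sigma)$. Lemma~\ref{l:tail}, with $\nu=0$ and small $q_0>0$, gives
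\begin{equation}\label{e:steep}
|v(\xi,t)|\le C_0\min\big\{1,\re^{-(c_*+\beta)(\xi+\sigma t)}\big\}.
\end{equation}

\head{Step 2: constant layers, $A>0$.} In the variable $\xi+(c_0-c_1)t$, the function $v$ solves~\eqref{e:v} with drift $c_1$. Its energy $\E_{c_1}$ in this variable is nonincreasing. By~\eqref{e:steep} it is $\mathrm O(\re^{c_1(c_0-\sigma-c_1)t})$, so it tends to zero as $t\to-\infty$. Hence $\E_{c_1}\le0$ for all $t$. Since $\Gamma>0$ in~\eqref{e:square}, we conclude that $v\equiv0$.

\head{Step 3: structure of nonconstant wake layers.} Let $U_*$ be nonconstant. Then
\begin{equation}\label{e:slow}
U_*-U_+\ \text{does not decay exponentially as }\xi\to\infty .
\end{equation}
Otherwise Step~2, with $\sigma=0$, would apply to the constant layer $U_+$ and the stationary solution $v=U_*-U_+$. In particular $U_+$ is not a saddle. So $f'(U_+)=0$, $|y(U_+)|=\frac13\ell$, and
\[
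f(u)-w_*=(u-U_+)^2(U_--u),\qquad |U_--U_+|=\ell .
\]
By the point symmetry of the cubic we may assume $U_->U_+$. Every nonconstant layer with this value of $w_*$ runs from the saddle $U_-$ to $U_+$. The identity $(\re^{c_0\xi}U')'=-\re^{c_0\xi}(f(U)-w_*)$ shows that $U'$ keeps its sign on each branch of the unstable manifold of $U_-$. Thus $U_*'<0$, and the only layers with this $w_*$ are $U_+$, $U_-$, and the translates of $U_*$. Up to translation and symmetry, there is at most one nonconstant wake layer.

\head{Step 4: the case $A=0$.} The operator $\mathcal L_*=\partial_\xi^2+c_0\partial_\xi+f'(U_*)$ is self-adjoint on $H$. It is unitarily equivalent to $\partial_\xi^2+f'(U_*)-\frac14c_0^2$ on $L^2(\R)$. For constant wake layers this gives $\mathcal L_*\le-\frac14c_0^2$.

For a nonconstant wake layer, the essential spectrum lies in $(-\infty,-\frac14c_0^2]$. The function $U_*'$ is a nowhere vanishing solution of $\mathcal L_*\phi=0$, so $\mathcal L_*\le0$ by Sturm's theorem. If $\phi$ lies in the kernel, then the constant $\re^{c_0\xi}(\phi U_*''-\phi'U_*')$ is integrable near $-\infty$ and hence zero. So $\phi$ is a multiple of $U_*'$. But $U_*'\notin H$, by~\eqref{e:slow} and the Cauchy--Schwarz inequality. The kernel is therefore trivial. By Step~3, there is $\lambda_*>0$ such that $\mathcal L_*\le-\lambda_*$ for all wake layers.

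We now apply Lemma~\ref{l:tail} with $c=c_0$, $\nu=\kappa\sigma$, $\kappa'=c_*$, and small $q_0>0$. This is allowed because~\eqref{e:order} and~\eqref{e:ks} give $k(c_0-k)>\kappa\sigma$ for $k=\kappa$ and for $k=c_*$. Since $\kappa<\frac12c_0<c_*$, we obtain $\|V(t)\|_H\le C\re^{-\kappa\sigma t}$. Hence
\[
\|V(t)\|_H\le C\re^{-\lambda_*(t-t_0)}\re^{-\kappa\sigma t_0}\to0\qquad\text{as }t_0\to-\infty .
\]

\head{Step 5: nonconstant layers, $A>0$.} We extend $v$ to $t>0$ as a solution of~\eqref{e:v}. It stays bounded because of the cubic term, and we enlarge $C_0$ so that $|v|\le C_0$ for all $t\in\R$. By~\eqref{e:cubic} and Step~3, there is $R\ge0$ such that for $\xi\ge R$
\[
\operatorname{sgn}(v)\big(f(U_*+v)-f(U_*)\big)\le g(|v|),\qquad g(\phi):=\beta^2\phi+\phi^2(\ell-\phi).
\]
For $\phi>0$ let $\pi(\phi)=\phi\,r(\phi)$, where $r(\phi)=\beta+(\ell-\phi)_+/\sqrt2$. A direct computation gives
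\[
\frac{\pi\pi'-c_1\pi+g}{\phi}=
\begin{cases}\beta^2-\beta r-\sqrt2\,\beta\phi,&\phi<\ell,\\ \beta(2\beta-c_1)+\phi(\ell-\phi),&\phi>\ell.\end{cases}
\]
Both expressions are nonpositive. Let $\Phi$ solve $\Phi'=-\pi(\Phi)$ with $\Phi(R)=C_0$. Since $\beta\le r\le c_*+\beta$ and $r(0)=c_*+\beta$, the function $\Phi$ is defined on $\R$, is decreasing, and satisfies
\[
\Phi(\xi)\ge C_0\min\{1,\re^{-(c_*+\beta)\xi}\},\qquad \Phi(\xi)=\mathrm O(\re^{-c_*\xi})\quad\text{as }\xi\to\infty .
\]
Fix $t_0<0$ and set $h(t)=\max\{0,-\sigma t_0-(c_0-c_1)(t-t_0)\}$. Since $c_0+h'\ge c_1$, the function $\Phi(\xi-h(t))$ is a weak supersolution of $\phi_t=\phi_{\xi\xi}+c_0\phi_\xi+g(\phi)$. It dominates $|v|$ at $\xi=R$, and also at $t=t_0$ by~\eqref{e:steep}. Hence $|v|\le\Phi(\xi-h(t))$ for $\xi\ge R$ and $t\ge t_0$. As $c_0-c_1>\sigma$, we have $h(t)=0$ for fixed $t$ once $t_0$ is negative enough. Therefore
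\begin{equation}\label{e:unif}
|v(\xi,t)|\le C\min\{1,\re^{-c_*\xi}\},\qquad \xi,t\in\R .
\end{equation}

Since $c_*>\frac12c_0$, the energy $\E(t)=\E_{c_0}[U_*,v(t)]$ is bounded on $\R$. By~\eqref{e:diss}, there are sequences $t_k\to\infty$ and $t_k\to-\infty$ along which $\|v_t\|_H\to0$. Along subsequences, $v(t_k)$ converges in $C^1_{\mathrm{loc}}$ to a stationary solution $v_\infty$ that obeys~\eqref{e:unif}. The energies converge too, by dominated convergence.

By Step~3, the layer $U_*+v_\infty$ is either $U_+$ or a translate $U_*(\cdot+\xi_1)$. The first option contradicts~\eqref{e:slow}. So does $\xi_1\ne0$, as one sees by summing the exponentially small differences $U_*(\xi+j|\xi_1|)-U_*(\xi+(j+1)|\xi_1|)$ over $j\ge0$. Thus $v_\infty=0$. The monotone function $\E$ tends to zero at both ends, so $v_t\equiv0$ and $v\equiv v_\infty=0$. \qed

\subsection{The interface and the leading edge}

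\begin{lemma}\label{l:lin}
Let $\eta\in(\eta_-,\frac12c_0)$, and let $V$ solve~\eqref{e:anc} with $A=0$.
\begin{itemize}
\item[(i)] If $U_*=U_0$ and $|V|\le C(1+|t|)\re^{-\eta\xi}$, then $V$ is a constant multiple of $U_0'$.
\item[(ii)] If $U_*=0$ and $|V|\le C\re^{-\eta\xi}$, then $V\equiv0$.
\end{itemize}
\end{lemma}

\begin{proof}
For (i), the essential spectrum of $\mathcal L_*$ lies in $(-\infty,\alpha-\frac14c_0^2]\subset(-\infty,0)$, and $U_0'\in H$. As in Step~4, $\mathcal L_*\le0$ with kernel spanned by $U_0'$. So $\mathcal L_*\le-\lambda<0$ on the orthogonal complement of $U_0'$. We apply Lemma~\ref{l:tail} with $\kappa=\eta$, $\kappa'=\kappa_+$, $q_0$ slightly larger than $\alpha$, and a small $\nu\in(0,\lambda)$. This gives $\|V(t)\|_H\le C\re^{-\nu t}$. Hence the component of $V$ orthogonal to $U_0'$ vanishes, and the other component is constant in time.

For (ii), comparison gives $|V|\le C\re^{-\eta\xi}\re^{(\eta^2-c_0\eta+\alpha)(t-t_0)}$ for $t\ge t_0$. This tends to zero as $t_0\to-\infty$.
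\end{proof}

\section{Nonlinear stability argument --- proof of Theorem~\ref{t:stab}}\label{s:stab}

In this section all solutions are written in the variable $\xi=x-\cps t$. We prove the theorem for all data with values in $\Q$.

\subsection{Damping in the wake}

\begin{lemma}[Compactness]\label{l:comp}
Let $\eps_n\to0$, and let $\u_n$ be solutions on $[-T_n,0]$ with $T_n\to\infty$. Suppose that $U_n(\xi_n+\cdot)\to U_*$ locally uniformly and that $0<A_n\to A<\infty$. Set
\[
(V_n,Z_n)(\xi,t)=A_n^{-1}\big(\u_n(\xi_n+\xi,t)-(U_n,W_n)(\xi_n+\xi)\big).
\]
Assume that there are $C,\kappa>0$ and $\sigma\in[0,c_0)$ such that, on each compact subset of $\R\times(-\infty,0]$,
\[
|(V_n,Z_n)|\le C(1+|t|)\re^{-\kappa(\xi+\sigma t)}\qquad\text{for large }n .
\]
Then $Z_n\to0$ locally uniformly. A subsequence of $V_n$ converges locally uniformly to a solution $V$ of~\eqref{e:anc}, and $AV$ is bounded.
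\end{lemma}

\begin{proof}
Let $c_n\to c_0$ be the speeds of the fronts. For each $S>0$, integration along characteristics gives
\[
Z_n(\xi,t)=\re^{-\eps_n\gamma S}Z_n(\xi+c_nS,t-S)+\eps_n\int_0^S\re^{-\eps_n\gamma s}V_n(\xi+c_ns,t-s)\,\de s .
\]
On a compact set, we thus have $\limsup_n\sup|Z_n|\le C'(1+S)\re^{-\kappa(c_0-\sigma)S}$, with $C'$ independent of $S$. Letting $S\to\infty$ shows that $Z_n\to0$. By~\eqref{e:cubic}, $V_n$ solves~\eqref{e:anc} with $(c_n,U_n(\xi_n+\cdot),A_n)$ in place of $(c_0,U_*,A)$ and with the extra term $-Z_n$. Since $|A_nV_n|\le2K$, interior estimates give the rest.
\end{proof}

\begin{prop}[Damping in the wake]\label{p:damp}
Let $\kappa$ and $\sigma$ satisfy~\eqref{e:ks}. There exist $T,R,\eps_0>0$ such that the following holds for all $\eps<\eps_0$, $\xi_0\le-R$, and $A>0$. If a solution satisfies
\[
|\u(\xi,t)-\Ups(\xi)|\le A\re^{-\kappa(\xi-\xi_0+\sigma(t-t_0))}\qquad\text{for }|\xi-\xi_0|\le T,\quad t_0-T\le t\le t_0,
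\]
then $|\u(\xi_0,t_0)-\Ups(\xi_0)|\le\frac1{16}A$.
\end{prop}

\begin{proof}
Otherwise there are counterexamples with $t_0=0$, $T_n\to\infty$, $\xi_n\to-\infty$, and $\eps_n\to0$. Their amplitudes $A_n$ are bounded, because $\Q$ is. Lemmas~\ref{l:wake} and~\ref{l:comp} yield a wake layer and a solution of~\eqref{e:anc} with $|V|\le\re^{-\kappa(\xi+\sigma t)}$ and $|V(0,0)|\ge\frac1{16}$. This contradicts Theorem~\ref{t:liou}.
\end{proof}

\subsection{Decay of the distance to the front}

We define the distance to the family of translates by
\begin{equation}\label{e:dist}
d(t)=\inf_{h\in\R}\|\u(\cdot+h,t)-\Ups\|_\eta .
\end{equation}
By~\eqref{e:gron}, $d(t)\le\re^{C(t-s)}d(s)$ for $t\ge s$. For small $\eps$ and small $D>0$ we also have
\begin{equation}\label{e:phase}
\|\u(\cdot+h_j,t)-\Ups\|_\eta\le D\ \text{ for }j=1,2\qquad\Longrightarrow\qquad|h_1-h_2|\le CD .
\end{equation}
Indeed, let $h=h_2-h_1\ge0$. Then $u(h_2,t)$ lies within $D$ of both $U(0)$ and $U(h)$, while Lemma~\ref{l:interface} gives $U(0)-U(h)\ge C^{-1}\min\{1,h\}$.

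\begin{prop}\label{p:half}
There exist $T,\delta,\eps_0>0$ such that, for $\eps<\eps_0$ and any solution on $[t-T,t]$,
\[
\sup_{[t-T,t]}d\le\delta\qquad\Longrightarrow\qquad d(t)\le\tfrac12\sup_{[t-T,t]}d .
\]
\end{prop}

\begin{proof}
Suppose not. Then there are $\eps_n\to0$, $T_n\to\infty$, and solutions $\u_n$ on $[-T_n,0]$ with
\[
0<D_n:=\sup_{[-T_n,0]}d_n\to0,\qquad d_n(0)>\tfrac12D_n .
\]
Choose shifts $h_n(t)$ for which the norm in~\eqref{e:dist} is at most $2D_n$, and translate $\u_n$ so that $h_n(0)=0$. Applying~\eqref{e:gron} and~\eqref{e:phase} on unit time intervals gives $|h_n(t)|\le C(1+|t|)D_n$. For fixed $b\in\R$, set
\[
\v_n^b(\xi,t)=\u_n(\xi+bD_n,t)-(U_n,W_n)(\xi).
\]
For $t$ in a bounded interval and large $n$, Lemma~\ref{l:interface} yields
\begin{equation}\label{e:vb}
|\v_n^b(\xi,t)|\le3D_n\re^{-\eta\xi}+C(1+|t|+|b|)D_n\min\{1,\re^{-\kappa_+\xi}\},\qquad\xi\in\R .
\end{equation}

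We first take $b=0$. By Lemma~\ref{l:comp} with $\xi_n=0$ and $A_n=D_n$, and by Lemma~\ref{l:lin}(i), a subsequence of $\v_n^0/D_n$ converges locally uniformly to $(b_0U_0',0)$ for some $b_0\in\R$. We now take $b=-b_0$ and write $\v_n=\v_n^b$. The $C^1_{\mathrm{loc}}$ convergence in Lemma~\ref{l:interface} shows that $\v_n/D_n\to0$ locally uniformly.

On the other hand, $\|\v_n(\cdot,0)\|_\eta\ge d_n(0)>\frac12D_n$. So there are points $\xi_n$, necessarily with $|\xi_n|\to\infty$, such that
\[
|\v_n(\xi_n,0)|\ge\tfrac18A_n,\qquad A_n:=4D_n\re^{-\eta\xi_n}.
\]
Since $0<\eta<\kappa_+$, estimate~\eqref{e:vb} gives $|\v_n|\le A_n\re^{-\eta(\xi-\xi_n)}$ on any box of fixed size around $(\xi_n,0)$, for large $n$. If $\xi_n\to-\infty$ along a subsequence, this contradicts Proposition~\ref{p:damp} with $(\kappa,\sigma)=(\eta,0)$. If $\xi_n\to\infty$, then $A_n\to0$ and $U_n(\xi_n+\cdot)\to0$. In that case Lemma~\ref{l:comp} yields a solution with $|V|\le\re^{-\eta\xi}$ and $|V(0,0)|\ge\frac18$, which contradicts Lemma~\ref{l:lin}(ii).
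\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:stab}]
\textbf{Weighted decay.} Let $T$ and $\delta$ be as in Proposition~\ref{p:half}. With $C$ from~\eqref{e:gron}, set $D=\re^{CT}E_0$, and choose $\delta_0$ so small that $\re^CD\le\delta$. Then $d\le D$ on $[0,T]$. Suppose that $d\le D$ on $[0,t]$ for some $t\ge T$. Then $d\le\delta$ on $[0,t+1]$, and Proposition~\ref{p:half} gives
\[
\sup_{[0,t+1]}d\le\max\Big\{D,\tfrac12\sup_{[0,t+1]}d\Big\}.
\]
Hence $d\le D$ for all times. Repeated use of the proposition gives $d(t)\le2^{-j}D$ for $t\ge jT$. That is, $d(t)\le CE_0\re^{-\mu t}$ with $\mu=(\log2)/T$.

Choose shifts $h_j$, with $h_0=0$, such that $\|\u(\cdot+h_j,j)-\Ups\|_\eta\le CE_0\re^{-\mu j}$ for $j=0,1,\dots$. By~\eqref{e:gron} and~\eqref{e:phase}, $|h_{j+1}-h_j|\le CE_0\re^{-\mu j}$. So $h_j$ converges exponentially to a limit $x_\infty$ with $|x_\infty|\le CE_0$. Lemma~\ref{l:interface} gives $\|\Ups(\cdot+h)-\Ups\|_\eta\le C|h|$ for $|h|\le1$, and~\eqref{e:wdecay} follows.

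\head{The region $x\ge c't$.} Choose $\sigma\in(c_0-c',c_0-c_*)$, and then $\kappa\in(0,\eta)$ with $\kappa\sigma<\min\{\mu,\lambda_*\}$. Let $T$ and $R$ now be given by Proposition~\ref{p:damp} for this pair, and decrease $\eps_0$ accordingly. Set
\[
\v(\xi,t)=\u(\xi+x_\infty,t)-\Ups(\xi),\qquad N(t)=\sup_{0\le s\le t}\ \sup_{\xi\in\R}\ \re^{\kappa(\xi+\sigma s)}|\v(\xi,s)| .
\]
By~\eqref{e:wdecay}, $\re^{\kappa(\xi+\sigma t)}|\v|\le C$ for $\xi\ge-R$. Since $\v$ is bounded, $N(t)$ is finite and $N(T)\le C$. For $\xi_0\le-R$ and $T\le t_0\le t$, Proposition~\ref{p:damp} applies with $A=N(t)\re^{-\kappa(\xi_0+\sigma t_0)}$. Therefore $N(t)\le\max\{C,\frac1{16}N(t)\}$, and so $N\le C$.

For $x\ge c't$ and small $\eps$, the point $\xi=x-\cps t-x_\infty$ satisfies $\xi+\sigma t\ge\frac12(c'-c_0+\sigma)t-C$. This proves~\eqref{e:cone}, after decreasing $\mu$.
\end{proof}

\section{Positivity and steepening in the leading edge}\label{s:edge}

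We return to the variable $x$ and consider data $(u_0,0)$ with $0\le u_0\le K$. Then
\begin{equation}\label{e:memory}
w(x,t)=\eps\int_0^t\re^{-\eps\gamma(t-s)}u(x,s)\,\de s,\qquad |w|\le\eps I,\qquad I(x,t):=\int_0^t|u(x,s)|\,\de s .
\end{equation}
We say that the solution is \emph{$\delta$-controlled} on a set if $u\ge0$ and $0\le w\le\delta u$ there. On such a set, $u_t\ge u_{xx}+f(u)-\delta u$. If $\delta\le1$, then also $u_t=u_{xx}+qu$ with $|q|\le C$.

\subsection{Three local estimates}

\begin{lemma}\label{l:local}
The following hold, with constants independent of $\eps$ and $u_0$.
\begin{itemize}
\item[(i)] \emph{(Growth).} There exist $R_0>0$ and $\theta\in(0,\frac12]$ with the following property. If the solution is $\frac\alpha2$-controlled on $\R\times[0,\min\{1,t\}]$ and on $[x-R_0,x+R_0]\times[0,t]$, then $u(x,t)\ge\theta\min\{1,I(x,t)\}$.
\item[(ii)] \emph{(Spreading).} Let $\theta_1>0$, $m<1-a$, and $0<c_1<c_0$. For every large $T$ there exist $R,\delta>0$ with the following property. If $t\ge1$, $u(x,t)\ge\theta_1$, and the solution is $\delta$-controlled on $[x-R,x+R]\times[t,t+T]$, then $u\ge m$ on $[x-c_1T,x+c_1T]\times[t+T-2,t+T]$.
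\item[(iii)] \emph{(Persistence).} There exist $m\in(\frac12,1-a)$ and $R_1,\delta_1>0$ with the following property. If $u(\cdot,s)\ge m$ on $[x-R_1,x+R_1]$ and $|w|\le\delta_1$ on $[x-R_1,x+R_1]\times[s,t]$, then $u(x,t)\ge m$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) For $s\le\min\{1,t\}$, the function $u(\cdot,s)$ lies between two fixed positive multiples of $\re^{s\partial_x^2}u_0$. The formula for the heat kernel gives $\re^{s\partial_x^2}u_0\le\sqrt{t/s}\,\re^{t\partial_x^2}u_0$ for $s\le t$. Hence
\begin{equation}\label{e:early}
I(x,t)\le Cu(x,t)\qquad\text{if }t\le1 .
\end{equation}
For $t>1$, take $R_0\ge2$ with $(\pi/R_0)^2\le\frac\alpha4$. We claim that there is $b>0$ such that
\begin{equation}\label{e:growth}
u(x,t)\ge b\min\big\{1,\re^{\alpha(t-s)/4}u(x,s)\big\},\qquad1\le s\le t .
\end{equation}
If $t-s\le1$, this is Harnack's inequality on a parabolic cylinder of radius $\sqrt{t-s}$. Otherwise, Harnack's inequality gives $u(x',s+1)\ge b_1u(x,s)$ for $|x'-x|\le\frac12R_0$, with a fixed $b_1>0$. We have $f(u)\ge\alpha u$ on $[0,1-2a]$. So, on this interval in $x'$ and for $t'\ge s+1$, the function
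\[
\min\big\{1-2a,\ b_1\re^{\alpha(t'-s-1)/4}u(x,s)\big\}\cos\frac{\pi(x'-x)}{R_0}
\]
is a subsolution of $u_t=u_{xx}+f(u)-\frac\alpha2u$. It vanishes at the endpoints, and comparison gives~\eqref{e:growth}.

If $u(x,t)\ge b$ we are done. Otherwise $u(x,s)\le b^{-1}\re^{-\alpha(t-s)/4}u(x,t)$ for all $s\in[1,t]$. Together with~\eqref{e:early} at time $1$, this gives $I(x,t)\le Cu(x,t)$.

(ii) By~\eqref{e:reg}, $u(x+\cdot,t)$ dominates $\phi=(\min\{\theta_1,1-a\}-C|\cdot|)_+$ on $[-R,R]$. By Theorem~\ref{t:AW}, for large $T$ the solution of~\eqref{e:Nag} with data $\phi$ is strictly larger than $m$ on $[-c_1T,c_1T]\times[T-2,T]$. If $R$ is large and $\delta$ is small, the same is true for the solution of $u_t=u_{xx}+f(u)-\delta u$ on $[-R,R]$ with data $\phi$ and zero boundary values. Our solution dominates the latter.

(iii) We have $f>0$ on $(-\infty,-a)\cup(0,1-a)$ and $\int_{-a}^{1-a}f=\frac1{12}(1-2a)>0$. So we can choose $m$ close to $1-a$, and then $\delta_1>0$, such that $f(m)>\delta_1$ and $\int_v^m(f-\delta_1)>0$ for all $v\in[-K,m)$. Let $\psi$ solve $\psi''+f(\psi)=\delta_1$ with $\psi(0)=m$ and $\psi'(0)=0$. It is even and satisfies $\frac12(\psi')^2=\int_\psi^m(f-\delta_1)$. Hence it decreases to $-K$ at some point $R_1>0$. Since $u\ge-K$ everywhere, comparison on $[x-R_1,x+R_1]$ gives $u\ge\psi(\cdot-x)$ during $[s,t]$.
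\end{proof}

\subsection{Positivity at young points}

\begin{prop}\label{p:pos}
Let $\theta$ be as in Lemma~\ref{l:local}. There exists $C_1>0$ such that, for every $\Lambda\ge1$, there is $\eps_0>0$ with the following property. If $\eps<\eps_0$, $0\le u_0\le M$, and $w(\cdot,0)=0$, then on the set $\{I<\Lambda\}$
\begin{equation}\label{e:pos}
u\ge\theta\min\{1,I\},\qquad0\le w\le\frac{\eps\Lambda}{\theta}u,\qquad|\partial_x\log(1+I)|\le C_1 .
\end{equation}
\end{prop}

\begin{proof}
Since $I$ increases with time, the second estimate follows from the first and~\eqref{e:memory}. We may also assume that $\Lambda$ is large. We run a continuity argument based on the hypothesis
\begin{equation}\label{e:boot}
u\ge\tfrac12\theta\min\{1,I\}\qquad\text{on }\{I<\Lambda,\ t\le t_1\}.
\end{equation}
It implies that the solution is $(2\eps\Lambda/\theta)$-controlled on this set. We take $\eps$ so small that $2\eps\Lambda/\theta\le1$.

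\head{Step 1: young points have young neighbors.} Fix $t\le t_1$ and set $J(x)=\int_0^tu(x,s)\,\de s$. Integrating~\eqref{e:FHN} in time gives
\[
J''=u(\cdot,t)-u_0-\int_0^t\big(f(u)-w\big)\de s .
\]
On the open set where $I(\cdot,t)<\Lambda$, we thus have $I=J\ge0$ and $|J''|\le C_1^2(1+J)$. The constant $C_1$ depends only on $a$ and $K$.

Let $x$ belong to this set and suppose that $J'(x)>0$; the case $J'(x)<0$ is symmetric. Let $(x_-,x]$ be the maximal interval on which $J'>0$ and $I<\Lambda$. On it $I=J\le J(x)<\Lambda$. So either $x_-$ is finite and $J'(x_-)=0$, or $x_-=-\infty$ and $J'\to0$ along a sequence. In both cases
\[
J'(x)^2\le2C_1^2\int_{x_-}^x(1+J)J'\le C_1^2\big(1+J(x)\big)^2 .
\]
This is the third estimate in~\eqref{e:pos}. It implies, for any $R>0$ and $t\le t_1$, that
\begin{equation}\label{e:nbr}
\big(1+I(x,t)\big)\re^{C_1R}<1+\Lambda\qquad\Longrightarrow\qquad I<\Lambda\ \text{ on }[x-R,x+R]\times[0,t].
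\end{equation}

\head{Step 2: choice of constants.} Take $m$, $R_1$, and $\delta_1$ from Lemma~\ref{l:local}(iii). Apply part (ii) of that lemma with this $m$, with $\theta_1=\frac12\theta$ and $c_1=\frac12c_0$, and with $T$ so large that $c_1T\ge R_1$. We obtain $R$ and $\delta$, and we may assume $R\ge R_0$ and $\delta\le\frac\alpha2$. Set $\Lambda_1=K(1+T)$. None of these constants depends on $\Lambda$. We assume that
\[
1+\Lambda>(1+\Lambda_1)\re^{C_1R},\qquad\frac{2\eps\Lambda}{\theta}\le\delta,\qquad\eps\Lambda\Big(1+\frac{2K}{\theta}\Big)\le\delta_1 .
\]

\head{Step 3: improving~\eqref{e:boot}.} Let $t\le t_1$ and $I(x,t)<\Lambda$. We show that $u(x,t)\ge\theta\min\{1,I(x,t)\}$.

Suppose first that $I(x,t)\le\Lambda_1$. By~\eqref{e:nbr}, the solution is $\delta$-controlled on $[x-R,x+R]\times[0,t]$. It is also $\delta$-controlled on $\R\times[0,\min\{1,t\}]$, where $I\le K$. So Lemma~\ref{l:local}(i) applies.

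Now suppose that $I(x,t)>\Lambda_1$. Let $s_0$ be the first time at which $I(x,s_0)=K$, and set $s=s_0+T$. Since $|u|\le K$, we have $s_0\ge1$ and $I(x,s)\le\Lambda_1$, so $s<t$. By~\eqref{e:boot}, $u(x,\cdot)\ge\frac12\theta$ on $[s_0,t]$. By~\eqref{e:nbr} and Lemma~\ref{l:local}(ii), we get $u(\cdot,s)\ge m$ on $[x-R_1,x+R_1]$.

Moreover, $t-s\le2\Lambda/\theta$, since $I(x,\cdot)$ grows at least at rate $\frac12\theta$ on $[s,t]$. On $[x-R_1,x+R_1]\times[s,t]$ we therefore have $I\le\Lambda+2K\Lambda/\theta$, and hence $|w|\le\delta_1$. Lemma~\ref{l:local}(iii) gives $u(x,t)\ge m\ge\theta$.

\head{Step 4: closing the argument.} Assume first that $\inf u_0>0$ and $u_0\le M+1$. Then~\eqref{e:boot} holds for small $t_1>0$. Suppose that the supremum $t_1$ of such times is finite. By continuity, \eqref{e:boot} holds up to $t_1$, and by Step~3 it holds with $\theta$ in place of $\frac12\theta$. We also have $\inf_xI(x,t_1)>0$. The functions $u$ and $I$ are continuous in time, uniformly in $x$, and the set $\{x:I(x,t)<\Lambda\}$ shrinks as $t$ grows. So~\eqref{e:boot} holds beyond $t_1$, a contradiction. This proves the first estimate in~\eqref{e:pos} for all times.

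For general $u_0$, we apply this to $u_0+\rho$ and let $\rho\downarrow0$. The first estimate passes to the limit, and Step~1 then gives the third.
\end{proof}

\subsection{Formation of a steep interface}

From now on $u_0$ satisfies~\eqref{e:data} with $\eta_1\in(\eta_-,\frac12c_0)$.

\begin{prop}\label{p:steep}
There exist $\theta_1,C_2>0$ such that, for every $R\ge1$, there is $\eps_0>0$ with the following property. For $\eps<\eps_0$ and each such solution, there are a time $t_0\ge2$, a nondecreasing function $X$, and a function $r(t)\to0$ such that for $t\ge t_0$:
\begin{itemize}
\item[(i)] $u(X(t),t)\ge\theta_1$;
\item[(ii)] $u(x,t)\ge0$ and $0\le w(x,t)\le u(x,t)/R$ for $x\ge X(t)-R$;
\item[(iii)] $|u(x,t)|\le C_2\re^{-\kappa_+(x-X(t))}+r(t)\re^{-\eta_1(x-X(t))}$ for all $x\in\R$.
\end{itemize}
\end{prop}

\begin{proof}
Both $\eta_1$ and $\kappa_+$ lie in $(\eta_-,\eta_+)$. So we can choose $0<c_2<c_1<c_0$ and $q_0>\alpha$ with
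\begin{equation}\label{e:rates}
k^2-c_2k+q_0\le0\qquad\text{for }k=\eta_1\text{ and }k=\kappa_+ .
\end{equation}
By~\eqref{e:reg}, there is $\iota\in(0,1)$ such that $|u|\le q_0-\alpha$ wherever $I\le\iota$ and $t\ge2$. Set $\theta_1=\theta\iota$. Take $T\ge2$, $R'$, and $\delta$ from Lemma~\ref{l:local}(ii), for these $\theta_1$ and $c_1$ and for $m=\frac12$. We use Proposition~\ref{p:pos} with
\[
1+\Lambda>(2+KT)\re^{C_1\max\{R,R'\}},\qquad\eps\Lambda/\theta\le\min\{\delta,1/R\}.
\]

Let $X(t)=\sup\{x:I(x,t)\ge\iota\}$. At a point where $u_0>0$, the estimate $I_t\ge\theta\min\{1,I\}$ forces $I$ to reach $\iota$. On the other hand, \eqref{e:gron} shows that $I(x,t)\to0$ as $x\to\infty$. So, from some time $t_0\ge2$ on, $X$ is finite and nondecreasing, and $I(X(t),t)=\iota$. Assertions (i) and (ii) now follow from~\eqref{e:pos} and~\eqref{e:nbr}.

Since $I(X(t),t+T)\le1+KT$, the solution is $\delta$-controlled on $[X(t)-R',X(t)+R']\times[t,t+T]$. Lemma~\ref{l:local}(ii) gives $I(X(t)+c_1T,t+T)\ge1$, so $X(t+T)\ge X(t)+c_1T$. Therefore
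\begin{equation}\label{e:speed}
X(t)-X(s)\ge c_1(t-s-T),\qquad t\ge s\ge t_0 .
\end{equation}

Choose $B$, depending on the solution, such that $|u(x,t_0)|\le B\re^{-\eta_1(x-c_2t_0)}$. Fix $t\ge t_0$, and for $s\in[t_0,t]$ define
\[
\bar u(x,s)=K\re^{-\kappa_+(x-X(t)-c_1T+c_2(t-s))}+B\re^{-\eta_1(x-c_2s)} .
\]
For $x\le X(s)$, estimate~\eqref{e:speed} gives $\bar u\ge K\ge|u|$. For $x>X(s)$ we have $0\le u\le q_0-\alpha$ and $w\ge0$, so $u_s\le u_{xx}+q_0u$. By~\eqref{e:rates}, $\bar u$ satisfies the opposite inequality. The maximum principle yields $|u|\le\bar u$. At $s=t$ this is (iii), with $C_2=K\re^{\kappa_+c_1T}$ and $r(t)=B\re^{-\eta_1(X(t)-c_2t)}$. Finally, $r(t)\to0$ by~\eqref{e:speed}.
\end{proof}

\section{Global selection --- proof of Theorem~\ref{t:global}}\label{s:glob}

For bounded functions, a bound on $\|\cdot\|_{\eta_1}$ implies a bound for every smaller positive rate, and the same is true of smallness. So we may assume $\eta_1<\frac12c_0$. Fix $\eta\in(\eta_-,\eta_1)$. Let $\delta_0$ be given by Theorem~\ref{t:stab}, for data with values in $\Q$ and for a speed in $(c_*,c')$. The distance $d(t)$ in~\eqref{e:dist} does not depend on the frame.

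We claim that, for small $\eps$, every solution satisfying~\eqref{e:data} has $d(t)<\delta_0$ at some time. Assertion (i) then follows by applying Theorem~\ref{t:stab} from that time on. Assertion (ii) follows from (i) and Theorem~\ref{t:exist}. For (iii), estimate~\eqref{e:gron} shows that nearby solutions also have $d<\delta_0$ at that time.

\head{Passing to the Nagumo equation.} Suppose that the claim fails. Then there are $\eps_n\to0$ and solutions $\u_n=(u_n,w_n)$ with $d_n(t)\ge\delta_0$ for all $t$. Passing to a subsequence, we may assume that Proposition~\ref{p:steep} applies to $\u_n$ with $R=n$. We shift time and space so that its conclusions hold for all $t\ge0$, with $r_n\le1/n$ and $X_n(0)=0$. Parts (ii) and (iii) of the proposition give
\begin{equation}\label{e:tight}
|\u_n(x,t)|\le C\min\big\{1,\re^{-\eta_1(x-X_n(t))}\big\}.
\end{equation}
Using this at $t=0$, together with~\eqref{e:gron} and part (i), we find $0\le X_n(t)\le C(1+t)$.

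By Helly's theorem and~\eqref{e:reg}, we can pass to a subsequence such that $X_n\to X$ pointwise and $u_n\to u$ locally uniformly on $\R\times[0,\infty)$. Part (ii) shows that $w_n\to0$ locally uniformly and that $u\ge0$. So $u$ solves~\eqref{e:Nag}, $X$ is nondecreasing, and
\begin{equation}\label{e:limit}
u(X(t),t)\ge\theta_1,\qquad0\le u(x,t)\le C\min\big\{1,\re^{-\kappa_+(x-X(t))}\big\}.
\end{equation}
Since $0<\eta<\eta_1$, estimate~\eqref{e:tight} shows that $\u_n(t)\to(u(t),0)$ in $\|\cdot\|_\eta$ for each $t$. By Lemma~\ref{l:interface}, the fronts converge to $(U_0,0)$ in the same norm. Hence
\begin{equation}\label{e:far}
\inf_{h\in\R}\|u(\cdot+h,t)-U_0\|_\eta\ge\delta_0\qquad\text{for all }t\ge0 .
\end{equation}

\head{The limit approaches the Nagumo front.} For $t\ge1$, the derivatives of $u$ obey the upper bound in~\eqref{e:limit}, because $X$ is nondecreasing. We write $u$ in the variable $\xi=x-c_0t$ and set
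\[
\E(t)=\E_{c_0}[0,u(t)]=\frac12\int_\R\re^{c_0\xi}\big(u_\xi+p_0(u)\big)^2\de\xi,\qquad\rho(t)=\re^{c_0(X(t)-c_0t)},
\]
using~\eqref{e:square}. Since $\kappa_+>\frac12c_0$, we have $\|u_\xi\|_H^2\le C\rho$. By~\eqref{e:poho}, $c_0\E\le\|u_t\|_H\|u_\xi\|_H$. With~\eqref{e:diss}, this gives
\[
\E'=-\|u_t\|_H^2\le-\frac{\E^2}{C\rho}.
\]
Suppose that $\E/\rho$ is bounded below by a positive constant for large $t$. Then $\E$ decays exponentially, and so does $\rho$. Thus $X(t)\le ct+C$ for some $c<c_0$. In view of~\eqref{e:limit}, this contradicts Theorem~\ref{t:AW}, applied to a solution lying below $u$.

So $\E(t_k)/\rho(t_k)\to0$ for some sequence $t_k\to\infty$. Along a subsequence, the functions $x\mapsto u(x+X(t_k),t_k)$, in the original variable, converge in $C^1_{\mathrm{loc}}$ and in $\|\cdot\|_\eta$ to a function $\phi$. It satisfies $\phi'=-p_0(\phi)$, $\phi(0)\ge\theta_1$, and $\phi(+\infty)=0$. Hence $\phi$ is a translate of $U_0$, which contradicts~\eqref{e:far}. This proves the claim and the theorem. \qed

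\section{Discussion}\label{s:disc}

\noindent\textbf{Sharpness of the decay rate.} Let $0<\eta_1<\sqrt2\,a$ and $u_0(x)=\min\{1,\re^{-\eta_1x}\}$. We show that~\eqref{e:cone} fails for all small $\eps$. Choose $\delta>0$ so small that $k=(\alpha-\delta)/\eta_1$ satisfies $k>\eta_1$ and $c:=\eta_1+k>c_0$. For small $\eps$ we have $c>\cps$.

If~\eqref{e:cone} held, then $|u|\le C\re^{-\mu't}$ for $x\ge ct$, with some $\mu'>0$. Together with~\eqref{e:gron}, this gives $|u|\le1-2a$ and $I<1$ in the region $\zeta:=x-ct-R\ge0$, for a large $R$. By Proposition~\ref{p:pos}, we have $u\ge0$ and $u_t\ge u_{xx}+(\alpha-\delta)u$ there. The function $\re^{-\eta_1\zeta}-\re^{-k\zeta}$ solves the corresponding linear equation and vanishes at $\zeta=0$. By comparison, $u$ dominates a fixed positive multiple of it for all time. So $u$ does not tend to zero along $\zeta=1$, a contradiction.

\head{The far wake.} Large perturbations are confined to $x<c't$, and our argument does not describe them there. For the small localized perturbations of~\cite{ACR}, convergence extends back to any speed above the group velocity of the wave train. Whether this is also true for compactly supported data remains open.

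\head{Pulled fronts and other systems.} In Theorem~\ref{t:liou}, the essential property of the speed is that it exceeds $c_*$. This suggests that a similar argument controls the wake of those pulled fronts in~\cite{CS} that select phase waves. Their leading edge has no spectral gap, so Proposition~\ref{p:half} would need a replacement. Our proof also relies on the separation of time scales and on the fast equation being scalar. It does not apply to general systems under spectral assumptions alone.

\end{document}
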